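\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{\textbf{Uniqueness of the Ricci Flow on Complete Manifolds with Special Holonomy}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\newenvironment{pf}[1][Proof]{\par\noindent\textbf{#1.}\ }{\hfill$\#$\par\medskip}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Chen and Zhu, a complete Ricci flow with bounded curvature is determined by its initial metric. Huang and Peng recently removed the assumption on the solution, for initial metrics with lower bounds on the Ricci curvature and the injectivity radius. Such metrics are almost Euclidean on a fixed scale. We treat a class of metrics which need not have any such scale. We prove that every complete Ricci flow starting from a metric with a parallel spinor is stationary. This covers all complete Calabi--Yau, hyperk\"ahler, $G_2$ and $\mathrm{Spin}(7)$ manifolds, with no condition at infinity on the initial metric or on the solution. The proof is a parabolic form of Witten's positive energy argument. It also gives a pseudolocality theorem for the volume which needs neither an upper curvature bound nor a lower volume bound.
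\end{abstract}

\section{Introduction}

Hamilton's Ricci flow \cite{Ha1} deforms a Riemannian metric $g_0$ on a connected manifold $M^n$ by the equation
\begin{equation}\label{RF}
\frac{\partial}{\partial t}g(t)=-2\Ric(g(t)),\qquad g(0)=g_0 .
\end{equation}
We call a solution \emph{complete} if it is smooth on $M\times[0,T]$ and every $g(t)$ is complete. On a closed manifold, Hamilton proved short time existence and uniqueness. For a complete $g_0$ with bounded curvature, Shi \cite{Sh} constructed a complete solution with bounded curvature, and Chen and Zhu \cite{CZ} showed that there is only one. The curvature bound in their theorem was later weakened by Kotschwar \cite{Ko}, Lee \cite{Le} and others.

For the linear heat equation, uniqueness fails without a growth condition. Chen \cite{Ch} discovered that for the Ricci flow, completeness alone can be enough. He called this \emph{strong uniqueness}, proved it for certain initial metrics in dimensions two and three, and asked whether it holds for $\mathbb R^n$. Topping \cite{T2} proved it for all surfaces. Huang and Peng \cite{HP1} have now proved it, for a short time, in all dimensions when $g_0$ has Ricci curvature bounded below and injectivity radius bounded away from zero. They deduce that a complete flow is stationary if $g_0$ is flat, or if $g_0$ is Ricci-flat with injectivity radius bounded away from zero. In the second case $g_0$ has bounded curvature, by \cite{An}.

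The argument of Huang and Peng goes through Perelman's pseudolocality theorem \cite{P}, which they extend to complete flows \cite{HP1,HP2}. It therefore needs a fixed scale on which $g_0$ is almost Euclidean. There is no such scale when the curvature is unbounded or the volume collapses at infinity, and pseudolocality is in fact false for collapsed metrics. In Topping's example (see \cite{Lu}), a flat cylinder of fixed length and small circumference $\delta$ is closed up by two caps. The resulting sphere disappears in time $O(\delta)$. On a cusp, a cap of this kind can even come in from infinity \cite{T1}.

Our main result gives strong uniqueness for all Ricci-flat metrics of special holonomy, whatever their geometry at infinity.

\begin{thm}\label{main}
Let $(M^n,g_0)$ be a complete Riemannian manifold whose universal cover is spin and carries a nonzero parallel spinor. Let $g(t)$, $t\in[0,T]$, be any complete solution of \eqref{RF}. Then $g(t)=g_0$ for all $t\in[0,T]$.
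\end{thm}

The hypothesis holds for every Ricci-flat K\"ahler metric, for every metric with holonomy in $G_2$ or $\mathrm{Spin}(7)$, and for products of these with each other and with flat metrics \cite{Wa}. These metrics obey no curvature bound. For instance, in the hyperk\"ahler metrics of Anderson, Kronheimer and LeBrun \cite{AKL} one may place the centers in very close pairs. The maximum of the curvature on a ball then grows faster than any prescribed function of the radius.

We deduce Theorem \ref{main} from a local estimate which is not restricted to Ricci-flat metrics. Here $R$ is the scalar curvature, $D$ is the Dirac operator, and $B(p,r)$ always denotes a ball of the initial metric.

\begin{thm}\label{local}
For all integers $n\geq2$ and $m\geq1$ there is a constant $C=C(n,m)$ with the following property. Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow on a spin manifold $M^n$. Let $p\in M$, $r>0$ and $\varepsilon\in[0,1]$. Suppose that at time $0$ the spinor bundle of $M$ has a smooth section $\psi_0$ over $B(p,3r)$, and that on this ball
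$$
|\psi_0|=1,\qquad |D\psi_0|\leq\varepsilon r^{-1},\qquad R\geq-\varepsilon^2r^{-2},\qquad \Ric\geq-r^{-2}.
$$
Then for every Borel set $E\subset B(p,r)$ and every $t\in[0,T]$,
\begin{equation}\label{volest}
\Vol_{g(t)}(E)\geq\Vol_{g_0}(E)-C\Big(\frac{\varepsilon t}{r^2}+\frac{t^m}{r^{2m}}\Big)\Vol_{g_0}(B(p,r)).
\end{equation}
\end{thm}

The ball may be arbitrarily collapsed and may have arbitrarily large curvature. Outside it, only completeness and the spin structure are used. The spin structure matters. The cylinder in Topping's example has a parallel spinor, but only for the spin structure that does not extend over the caps, and \eqref{volest} fails there.

To describe the proof, suppose that $\psi_0$ is parallel and has length one. Chen and Zhu couple the Ricci flow with the harmonic map flow. We couple it instead with the linear heat equation $\partial_t\psi=\Delta\psi$ for spinors, which can be solved with no control of the geometry. The function $\eta=1-|\psi|^2$ is nonnegative, and so is $R$. The key estimate is the pointwise inequality
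\begin{equation}\label{key}
|D\psi|^2\leq\tfrac14R\,\eta .
\end{equation}
Together with the Lichnerowicz formula, it gives formally
$$
\frac{d}{dt}\int_M\eta\,d\mu\leq-\frac12\int_MR\,d\mu .
$$
Since $\eta=0$ initially, $R$ must vanish. Two difficulties remain. We must prove \eqref{key} with no growth bound on $D\psi$, and we must localize the integral with no bound on the distortion of distances. For the first we add a small multiple of $\eta$, which produces a quadratic absorption term. For the second we use a solution of the heat equation as a cutoff function. Its time derivative is controlled by $\sqrt R$, so the resulting error is absorbed by the term $-\frac12R$.

Several ingredients come from earlier work. The use of the Lichnerowicz formula follows Witten \cite{W1}, who also found the role of the spin structure in the stability of a small circle \cite{W2}. Parallel spinors were used to prove linear stability by Dai, Wang and Wei \cite{DWW}. Spinors have been applied to Ricci flows that are closed or have prescribed asymptotics in \cite{BO,LO}. The maximum principle with quadratic absorption goes back to Chen \cite{Ch}, and the idea of bounding the Laplacian of a heat solution by the scalar curvature is due to Bamler and Zhang \cite{BZ}. To our knowledge, \eqref{key} is new.

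In the theory of surgery, uniqueness is applied to sequences of flows whose initial metrics converge. Theorem \ref{local} gives a statement of this type.

\begin{cor}\label{seq}
Let $(M,g_0)$ be a complete spin manifold with a nonzero parallel spinor, exhausted by open sets $U_i$. Let $g_i(t)$, $t\in[0,T_i]$, be complete Ricci flows on spin manifolds $M_i$ of the same dimension, with $\sup_iT_i<\infty$. Suppose that $\Phi_i:U_i\to M_i$ are embeddings which preserve the spin structures, and that $\Phi_i^*g_i(0)\to g_0$ in $C^\infty_{loc}$. Then for every compact $E\subset M$,
$$
\liminf_{i\to\infty}\ \inf_{t\in[0,T_i]}\Vol_{g_i(t)}(\Phi_i(E))\geq\Vol_{g_0}(E).
$$
\end{cor}

We do not settle strong uniqueness for general collapsed metrics of bounded curvature, or for Ricci-flat metrics of generic holonomy. Also, Theorem \ref{local} controls the volume and not the curvature.

Section 2 contains the pointwise estimates for the spinor heat flow. In Section 3 we integrate them and prove the results stated above.

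\section{Spinor heat flow coupled with the Ricci flow}

Let $g(t)$ be a Ricci flow on a spin manifold $M^n$. An orthonormal frame that evolves by $\partial_te_a=\Ric(e_a)$ stays orthonormal (Uhlenbeck's trick, see \cite{Ha2}). This identifies the spinor bundles of all the metrics $g(t)$ with one bundle. Its fiber metric is independent of $t$, while its connection $\nabla$ depends on $t$. We write $\langle\cdot,\cdot\rangle$ for the real part of the fiber metric, and we put $\Box=\partial_t-\Delta$, where $\Delta=\operatorname{tr}\nabla^2$. Our convention is $e_i\cdot e_j+e_j\cdot e_i=-2\delta_{ij}$, and $|X\cdot\psi|=|X||\psi|$. The Dirac operator $D=\sum e_i\cdot\nabla_i$ is formally self-adjoint and satisfies (see \cite{LM})
\begin{equation}\label{lich}
|D\psi|\leq\sqrt n\,|\nabla\psi|,\qquad D(f\psi)=fD\psi+\nabla f\cdot\psi,\qquad D^2=-\Delta+\tfrac14R .
\end{equation}

Assume now the hypotheses of Theorem \ref{local}, with $r=1$ and $0<T\leq1$. The letter $C$ denotes constants that depend only on $n$ and $m$. Multiplying $\psi_0$ by a cutoff function equal to $1$ on $B(p,2)$, we may assume that $\psi_0$ is defined on $M$ and that $|\psi_0|\leq1$. The construction of Cheeger and Colding \cite[Theorem 6.33]{CC} uses only the lower Ricci bound on $B(p,3)$. It gives a smooth function $v_0:M\to[0,1]$ with compact support in $B(p,2)$ such that
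$$
v_0=1\ \text{ on }B(p,1),\qquad|\nabla v_0|\leq G,\qquad|\Delta v_0|\leq G^2,
$$
where $G=G(n)\geq1$. We consider the equations
\begin{equation}\label{heat}
\Box\psi=0,\quad\psi(\cdot,0)=\psi_0,\qquad\qquad\Box v=0,\quad v(\cdot,0)=v_0 .
\end{equation}
This section is devoted to the following estimates.

\begin{thm}\label{ptwise}
The equations \eqref{heat} have smooth solutions on $M\times[0,T]$ with $|\psi|\leq1$, $0\leq v\leq1$ and $|\nabla v|\leq G$. Moreover there is a constant $C_1=C_1(n,m)$ such that, with
$$
\lambda=\varepsilon+C_1T^m,\qquad\rho=R+\lambda^2,\qquad\eta=1-|\psi|^2,
$$
the following hold on the set $\{v>\frac12\}$:
\begin{equation}\label{three}
\rho\geq0,\qquad|D\psi|\leq\lambda+\tfrac12\sqrt{\rho\eta},\qquad|\Delta v|\leq C_1+G\sqrt\rho .
\end{equation}
\end{thm}

\subsection{A maximum principle on complete flows}

The two lemmas of this subsection hold for every complete Ricci flow. They are known (see \cite{P,Ch,HP1}), and we include the short proofs. The constant $C_0$ depends on the solution, but it will not enter the final estimates.

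\begin{lem}\label{cutoff}
There are a constant $C_0$ and compactly supported Lipschitz functions $\zeta=\zeta_A:M\times[0,T]\to[0,1]$, $A\geq2$, such that $\zeta_A=1$ on any given compact set for large $A$, and
\begin{equation}\label{zeta}
|\nabla\zeta|^2\leq C_0A^{-2}\zeta,\qquad\Box\zeta\leq C_0A^{-1}.
\end{equation}
These inequalities hold almost everywhere. They also hold in the barrier sense: each point has a neighborhood with a smooth function $\tilde\zeta\leq\zeta$ which, at that point, equals $\zeta$ and satisfies \eqref{zeta}. Finally, for each $t$ and each locally Lipschitz $f\geq0$,
\begin{equation}\label{weak}
\int_Mf\,\partial_t\zeta\,d\mu\leq\int_M\big(-\langle\nabla f,\nabla\zeta\rangle+C_0A^{-1}f\big)\,d\mu,
\end{equation}
where $d\mu=d\mu_t$ is the volume element of $g(t)$.
\end{lem}

\begin{pf}
Fix $o\in M$ and let $d(x,t)=d_{g(t)}(o,x)$. Given $t_0$ and $L$, the closed $g(t_0)$-ball of radius $2L+1$ about $o$ is compact. For $t$ near $t_0$ we have $g(t)\geq\frac14g(t_0)$ on this ball, so it contains $\{d(\cdot,t)\leq L\}$. It follows that $d$ is locally Lipschitz and proper on $M\times[0,T]$. In particular $\Ric$ is bounded on $\{d\leq1\}$. By \cite[Lemma 8.3(a)]{P}, $\Box d$ is then bounded below on $\{d\geq2\}$ in the barrier sense.

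Choose a smooth nonincreasing $\theta$ with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$. Then $\zeta=\theta(d/A)^2$ satisfies \eqref{zeta}. For fixed $t$, the function $\zeta$ is smooth in space and time near every point outside the cut locus of $o$, which has measure zero. Since $d(\cdot,t)$ is locally semiconcave away from $o$, the distributional Laplacian of $\zeta(\cdot,t)$ is at least its pointwise Laplacian. This gives \eqref{weak}.
\end{pf}

\begin{lem}\label{MP}
Let $w$ be continuous on $M\times[0,T]$, with $w(\cdot,0)\leq0$. Suppose that on $\{w>0\}$ it is smooth and satisfies $\Box w\leq-\beta w^2$, where $\beta>0$. Then $w\leq0$.
\end{lem}

\begin{pf}
Suppose that $\zeta w$ has a positive maximum. It is attained at a positive time, and $\tilde\zeta w$ has a local maximum at the same point. There $\nabla w=-w\nabla\tilde\zeta/\zeta$, and so
$$
0\leq\Box(\tilde\zeta w)=\zeta\Box w+w\Box\tilde\zeta+2w\frac{|\nabla\tilde\zeta|^2}{\zeta}\leq-\beta\zeta w^2+\frac{3C_0}{A}w .
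$$
Thus $\zeta w\leq3C_0/(\beta A)$ everywhere. Let $A\to\infty$.
\end{pf}

\subsection{Localization by the heat equation}

We first solve \eqref{heat}. Let $M_1\subset M_2\subset\cdots$ be an exhaustion of $M$ by smooth compact domains, with $B(p,3)\subset M_1$ and with the support of $\psi_0$ in the interior of $M_1$. If $M$ is closed, take $M_j=M$. Let $\psi_j$ and $v_j$ solve \eqref{heat} on $M_j\times[0,T]$ with zero boundary values. Since $\Box|\psi_j|^2=-2|\nabla\psi_j|^2$, the usual maximum principle gives $|\psi_j|\leq1$. It also gives $0\leq v_j\leq v_{j+1}\leq1$. By local parabolic estimates up to $t=0$, a subsequence converges smoothly on compact subsets of $M\times[0,T]$ to solutions $\psi$ and $v$ of \eqref{heat}. They satisfy $|\psi|\leq1$ and $0\leq v_j\leq v\leq1$.

We recall the standard identities along the Ricci flow:
\begin{equation}\label{std}
\Box R=2|\Ric|^2,\qquad\Box|\nabla v|^2=-2|\nabla^2v|^2,\qquad\Box\Delta v=2\langle\Ric,\nabla^2v\rangle .
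\end{equation}

\begin{lem}\label{grad}
We have $|\nabla v|\leq G$ on $M\times[0,T]$.
\end{lem}

\begin{pf}
Suppose that $\zeta|\nabla v|^2+2C_0A^{-1}v^2$ exceeds $G^2+2C_0A^{-1}$ somewhere. Then it attains its maximum at a point where $t>0$ and $\zeta|\nabla v|^2>0$. At this point
$$
\Box(\tilde\zeta|\nabla v|^2)\leq-2\zeta|\nabla^2v|^2+4|\nabla\tilde\zeta||\nabla v||\nabla^2v|+\frac{C_0}{A}|\nabla v|^2\leq\frac{3C_0}{A}|\nabla v|^2,
$$
while $\Box(2C_0A^{-1}v^2)=-4C_0A^{-1}|\nabla v|^2$. The sum is negative, which is impossible at a maximum. The lemma follows by letting $A\to\infty$.
\end{pf}

For $c>0$ let $\Omega_c=\{v>c\}\subset M\times[0,T]$. The initial slice of $\Omega_c$ lies in $B(p,2)$. These sets will take the place of parabolic neighborhoods.

\begin{lem}\label{LMP}
Let $c,\beta>0$, and let $w$ be smooth on $M\times[0,T]$. Suppose that $w\leq0$ on $\Omega_c\cap\{t=0\}$ and that $\Box w\leq-\beta w^2$ on $\Omega_c\cap\{w>0\}$. Then
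$$
w\leq\frac{C\,t^{2m}}{\beta\,(v-c)^{4m+2}}\qquad\text{on }\Omega_c .
$$
\end{lem}

\begin{pf}
Let $q=4m+2$ and $\tau>0$. On $\Omega_c$ define
$$
h=\frac{K(t+\tau)^{2m}}{\beta(v-c)^q},\qquad s=\frac{t+\tau}{(v-c)^2}.
$$
Since $\Box v=0$ and $|\nabla v|\leq G$,
$$
\Box h+\beta h^2\geq\frac{h}{t+\tau}\big(2m-q(q+1)G^2s+Ks^{2m+1}\big).
$$
Choose $K=K(n,m)$ so that the bracket is nonnegative for all $s\geq0$. Then, wherever $w>h$,
$$
\Box(w-h)\leq-\beta(w^2-h^2)\leq-\beta(w-h)^2 .
$$
As $h\to\infty$ at every point of $\{v=c\}$ in the closure of $\Omega_c$, the function $(w-h)_+$ extends by zero to a continuous function on $M\times[0,T]$. It vanishes by Lemma \ref{MP}. Let $\tau\to0$.
\end{pf}

\subsection{The estimate for the Dirac operator}

When $D$ is commuted with the heat operator, the derivatives of the curvature cancel and only the Ricci tensor remains.

\begin{lem}\label{evol}
We have
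$$
\Box(1-|\psi|^2)=2|\nabla\psi|^2,\qquad\Box(D\psi)=\sum_j\Ric(e_j)\cdot\nabla_j\psi .
$$
In particular $|\Box(D\psi)|\leq|\Ric||\nabla\psi|$.
\end{lem}

\begin{pf}
The first identity is immediate. For the second we need the variation of $D$, which is a special case of the formula of Bourguignon and Gauduchon \cite{BG}. In an evolving frame, Clifford multiplication by $e_a$ is a constant matrix, and
$$
\nabla_X\psi=X(\psi)+\tfrac14\sum_{a,b}g(\nabla_Xe_a,e_b)\,e_a\cdot e_b\cdot\psi .
$$
Let $X$ be independent of $t$. From $\partial_te_a=\Ric(e_a)$ and $\partial_t\Gamma_{ij}^k=-g^{kl}(\nabla_iR_{jl}+\nabla_jR_{il}-\nabla_lR_{ij})$ we get
$$
\partial_t\big[g(\nabla_Xe_a,e_b)\big]=(\nabla_b\Ric)(X,e_a)-(\nabla_a\Ric)(X,e_b).
$$
Hence
$$
(\partial_tD)\psi=\sum_{i,j}R_{ij}\,e_i\cdot\nabla_j\psi+\tfrac14\sum_{i,a,b}\nabla_bR_{ia}\,e_i\cdot(e_a\cdot e_b-e_b\cdot e_a)\cdot\psi .
$$
Now $e_a\cdot e_b-e_b\cdot e_a=2e_a\cdot e_b+2\delta_{ab}$ and $\sum_{i,a}\nabla_bR_{ia}\,e_i\cdot e_a=-\nabla_bR$. By the contracted Bianchi identity, the last term therefore equals
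$$
\tfrac12\big(-\nabla R+\tfrac12\nabla R\big)\cdot\psi=-\tfrac14\nabla R\cdot\psi .
$$
On the other hand, \eqref{lich} gives $D\Delta\psi=\Delta D\psi+\frac14\nabla R\cdot\psi$. The second identity follows, since $\partial_t(D\psi)=(\partial_tD)\psi+D\Delta\psi$. Finally, $\sum_j|\Ric(e_j)||\nabla_j\psi|\leq|\Ric||\nabla\psi|$.
\end{pf}

So the source term of $D\psi$ is at most half the geometric mean of the source terms of $R$ and $1-|\psi|^2$. The next lemma transfers this relation to the quantities themselves.

\begin{lem}\label{cone}
Let $\Lambda$ be a constant with $R+\Lambda\geq0$ on $\Omega_{1/4}$. Let $\sigma$ be a smooth spinor field or function, $\xi$ a smooth function, and $N$ a nonnegative function, such that on $M\times[0,T]$
$$
0\leq\xi\leq G^2,\qquad\Box\xi=2N^2,\qquad|\sigma|\leq\sqrt n\,N,\qquad|\Box\sigma|\leq|\Ric|\,N .
$$
If $|\sigma|\leq b$ on $B(p,2)$ at $t=0$, then
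$$
|\sigma|\leq b+CT^m+\tfrac12\sqrt{(R+\Lambda)\xi}\qquad\text{on }\Omega_{1/2}.
$$
\end{lem}

\begin{pf}
Let $\delta=T^m$ and $z=(|\sigma|^2+\delta^2)^{1/2}$. Since $|\nabla z|\leq|\nabla\sigma|$,
$$
z\,\Box z=\langle\sigma,\Box\sigma\rangle-|\nabla\sigma|^2+|\nabla z|^2\leq z\,|\Ric|\,N .
$$
For a constant $a>0$ put
$$
w=z-\delta-b-\delta\xi-\frac14\Big(a(R+\Lambda)+\frac\xi a\Big).
$$
By \eqref{std},
$$
\Box w\leq|\Ric|N-2\delta N^2-\frac12\Big(a|\Ric|^2+\frac{N^2}{a}\Big)\leq-2\delta N^2 .
$$
On $\Omega_{1/4}$ we have $w\leq|\sigma|-b$. So on this set $w\leq0$ at $t=0$, and $\Box w\leq-\frac{2\delta}{n}w^2$ wherever $w>0$. Lemma \ref{LMP} gives $w\leq CT^{2m}/\delta=CT^m$ on $\Omega_{1/2}$. Thus
$$
|\sigma|\leq b+CT^m+\frac14\Big(a(R+\Lambda)+\frac\xi a\Big)\qquad\text{on }\Omega_{1/2},
$$
with $C$ independent of $a$ and $\Lambda$. At each point, take the infimum over $a$.
\end{pf}

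\begin{pf}[Proof of Theorem \ref{ptwise}]
Only \eqref{three} remains to be shown. The function $w=-R-\varepsilon^2$ satisfies $\Box w\leq-\frac2nR^2\leq-\frac2nw^2$ wherever $w>0$. By Lemma \ref{LMP} with $c=\frac18$, we have $R\geq-\varepsilon^2-CT^{2m}$ on $\Omega_{1/4}$. So $\rho\geq0$ there if $C_1$ is large.

By Lemma \ref{evol}, Lemma \ref{grad} and \eqref{std}, we may now apply Lemma \ref{cone} with $\Lambda=\lambda^2$ to
$$
(\sigma,\xi,N,b)=\big(D\psi,\ \eta,\ |\nabla\psi|,\ \varepsilon\big)
$$
and to
$$
(\sigma,\xi,N,b)=\big(\tfrac12\Delta v,\ G^2-|\nabla v|^2,\ |\nabla^2v|,\ \tfrac12G^2\big).
$$
The constant in that lemma does not depend on $C_1$. Hence the other two inequalities hold if $C_1$ is large.
\end{pf}

\section{The uniqueness of the Ricci flow}

\subsection{Preliminary integral estimates}

We keep the notation and assumptions of Theorem \ref{ptwise}, and we put
$$
y=\big(v-\tfrac12\big)_+,\qquad V=\Vol_{g_0}(B(p,1)).
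$$
Then $0\leq y\leq\frac12$, $\lambda\leq C$, and \eqref{three} holds wherever $y>0$. We do not know that $y$ has compact support, so we first check that the integrals we need are finite. The letter $C'$ denotes constants that may depend on the solution but not on $A$.

\begin{prop}\label{finite}
We have $\int_My\,d\mu\leq CV$ for all $t\in[0,T]$, and
$$
\int_0^T\!\!\int_M|\nabla\psi|^2y^3\,d\mu\,dt<\infty .
$$
\end{prop}

\begin{pf}
The function $y_j=(v_j-\frac12)_+$ is a weak subsolution of the heat equation, and it vanishes near $\partial M_j$. Since $v_j\leq v$, we have $R\geq-\lambda^2$ wherever $y_j>0$. As $\partial_td\mu=-R\,d\mu$, it follows that $\frac{d}{dt}\int y_j\,d\mu\leq\lambda^2\int y_j\,d\mu$. Monotone convergence and the Bishop--Gromov inequality give
$$
\int_My\,d\mu\leq e^{\lambda^2}\Vol_{g_0}(B(p,2))\leq CV .
$$

Next let $f=|\psi|^2y^3$. Then $|\nabla f|\leq2|\nabla\psi|y^3+3Gy$ and
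$$
\Box f\leq-2|\nabla\psi|^2y^3+12G|\nabla\psi|y^2\leq-|\nabla\psi|^2y^3+36G^2y .
$$
By \eqref{weak}, and then by $|\nabla\zeta|^2\leq C_0\zeta$,
\begin{align*}
\frac{d}{dt}\int_Mf\zeta\,d\mu&\leq\int_M\big(\zeta\Box f+2|\nabla f||\nabla\zeta|+C'y\big)\,d\mu\\
&\leq\int_M\big(-\tfrac12\zeta|\nabla\psi|^2y^3+C'y\big)\,d\mu .
\end{align*}
Integrate over $[0,T]$ and let $A\to\infty$.
\end{pf}

\subsection{The energy inequality}

\begin{prop}\label{energy}
We have
$$
\int_0^T\!\!\int_M\rho\,y^{2m+1}\,d\mu\,dt\leq C(\varepsilon T+T^m)V .
$$
\end{prop}

\begin{pf}
By \eqref{lich},
$$
\partial_t\eta-R\eta=-2\langle\Delta\psi,\psi\rangle-R\eta=2\langle D^2\psi,\psi\rangle-\tfrac12R(1+\eta).
$$
Let $\phi=y^k$, where $3\leq k\leq2m+1$. We multiply by $\phi\zeta$ and move one factor $D$ across by self-adjointness. This gives
\begin{equation}\label{ident}
\frac{d}{dt}\int_M\eta\phi\zeta\,d\mu=\int_M\zeta Q\,d\mu+\int_M\big(2\phi\langle D\psi,\nabla\zeta\cdot\psi\rangle+\eta\phi\,\partial_t\zeta\big)\,d\mu,
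\end{equation}
where
$$
Q=\big(2|D\psi|^2-\tfrac12R(1+\eta)\big)\phi+\eta\,\partial_t\phi+2\langle D\psi,\nabla\phi\cdot\psi\rangle .
$$

The function $Q$ vanishes where $y=0$. Where $y>0$ we use \eqref{three} and $0\leq\eta\leq1$. First,
\begin{align*}
2|D\psi|^2-\tfrac12R(1+\eta)&\leq\big(2\lambda^2+2\lambda\sqrt\rho+\tfrac12\rho\eta\big)-\tfrac12\rho-\tfrac12\rho\eta+\lambda^2\\
&\leq-\tfrac38\rho+11\lambda^2 .
\end{align*}
Second, since $\partial_tv=\Delta v$ and $\eta\leq\sqrt\eta$,
\begin{align*}
\eta\,\partial_t\phi+2|D\psi||\nabla\phi|&\leq ky^{k-1}\big(C_1\eta+2G\lambda+2G\sqrt{\rho\eta}\big)\\
&\leq\tfrac18\rho y^k+C\eta y^{k-2}+C\lambda y .
\end{align*}
Therefore
\begin{equation}\label{Q}
Q\leq-\tfrac14\rho y^k+C\eta y^{k-2}+C\lambda y .
\end{equation}

By \eqref{zeta}, \eqref{weak} and the bounds $|D\psi|\leq\sqrt n|\nabla\psi|$ and $|\nabla\eta|\leq2|\nabla\psi|$, the last integral in \eqref{ident} is at most
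$$
\frac{C'}{A}\int_M\big(|\nabla\psi|y^3+y\big)\,d\mu\leq\frac{C'}{A}\int_M\big(|\nabla\psi|^2y^3+y\big)\,d\mu .
$$
The time integral of the right side tends to zero as $A\to\infty$, by Proposition \ref{finite}. Also $\eta\phi=0$ at $t=0$, because $|\psi_0|=1$ on $B(p,2)$. We integrate \eqref{ident} in time, insert \eqref{Q}, and let $A\to\infty$. With $F_k=\sup_{t\in[0,T]}\int_M\eta y^k\,d\mu$, the result is
$$
F_k+\int_0^T\!\!\int_M\rho y^k\,d\mu\,dt\leq CTF_{k-2}+C\lambda TV .
$$
Proposition \ref{finite} gives $F_1\leq CV$. Taking $k=3,5,\dots,2m+1$ in turn, we bound the left side for $k=2m+1$ by $C(T^m+\lambda T)V$. Since $\lambda=\varepsilon+C_1T^m$, this proves the proposition.
\end{pf}

\subsection{Proof of the main theorems}

\begin{pf}[Proof of Theorem \ref{local}]
By scaling we may assume $r=1$, and by shortening the time interval we may assume $t=T>0$. Choose $T_0=T_0(n,m)\in(0,1]$ with $C_1T_0+G\sqrt{T_0}\leq\frac18$. If $T\geq T_0$, then \eqref{volest} is trivial once $C\geq T_0^{-m}$. So let $T<T_0$.

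For $x\in B(p,1)$ we have $v(x,0)=1$. Let $\tau(x)$ be the largest $\tau\in[0,T]$ such that
$$
v(x,\cdot)\geq\tfrac34\ \text{ on }[0,\tau]\qquad\text{and}\qquad\int_0^\tau\rho(x,s)\,ds\leq1,
$$
and put $I(x)=\int_0^{\tau(x)}\rho(x,s)\,ds$. By \eqref{three} and the Cauchy--Schwarz inequality,
$$
v(x,\tau(x))\geq1-C_1T-G\sqrt{TI(x)}\geq\tfrac78 .
$$
Hence either $\tau(x)=T$ or $I(x)=1$.

Write $d\mu_s=J(\cdot,s)\,d\mu_0$, so that $J(x,s)=\exp(-\int_0^sR(x,s')\,ds')$. Since $R\leq\rho$, we have $J(x,s)\geq e^{-I(x)}\geq e^{-1}$ for $s\leq\tau(x)$. In both of the above cases it follows that
$$
J(x,T)\geq1-I(x).
$$
Moreover $y(x,s)\geq\frac14$ for $s\leq\tau(x)$. So Proposition \ref{energy} gives
$$
\int_{B(p,1)}I\,d\mu_0\leq e\,4^{2m+1}\int_0^T\!\!\int_M\rho\,y^{2m+1}\,d\mu\,dt\leq C(\varepsilon T+T^m)V .
$$
Integrating the lower bound for $J(\cdot,T)$ over $E$ yields \eqref{volest}.
\end{pf}

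\begin{pf}[Proof of Theorem \ref{main}]
The lift of $g(t)$ to the universal cover is again a complete solution. So we may assume that $M$ itself is spin and has a parallel spinor of length one. Then $g_0$ is Ricci-flat (see \cite{Wa}). Lemma \ref{MP}, applied to $w=-R$, shows that $R\geq0$ on $M\times[0,T]$.

Fix $p\in M$, a compact set $E\subset M$ and an integer $m>n/2$. Theorem \ref{local} applies with $\varepsilon=0$ for every $r>0$, and $\Vol_{g_0}(B(p,r))\leq Cr^n$ by Bishop's inequality. For all large $r$ we obtain
$$
0\leq\int_0^T\!\!\int_ER\,d\mu\,dt=\Vol_{g_0}(E)-\Vol_{g(T)}(E)\leq CT^mr^{n-2m}.
$$
Letting $r\to\infty$ shows that $R\equiv0$. The equation $\Box R=2|\Ric|^2$ then gives $\Ric\equiv0$. Thus $g(t)=g_0$ for all $t\in[0,T]$.
\end{pf}

\begin{pf}[Proof of Corollary \ref{seq}]
Fix $p\in M$, $m>n/2$, $\varepsilon\in(0,1]$, and $r$ with $E\subset B(p,r/2)$. For large $i$, the $g_i(0)$-ball of radius $3r$ about $\Phi_i(p)$ lies in $\Phi_i(B(p,4r))$. We identify the spinor bundles of $\Phi_i^*g_i(0)$ and $g_0$ isometrically, as in \cite{BG}. The spin connections then converge on compact sets. So for large $i$ the parallel spinor of length one satisfies the hypotheses of Theorem \ref{local} on this ball. With $T=\sup_iT_i$, we conclude that
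$$
\liminf_{i\to\infty}\ \inf_{t\in[0,T_i]}\Vol_{g_i(t)}(\Phi_i(E))\geq\Vol_{g_0}(E)-C\big(\varepsilon Tr^{n-2}+T^mr^{n-2m}\big).
$$
Let first $\varepsilon\to0$ and then $r\to\infty$.
\end{pf}

\begin{thebibliography}{99}

\bibitem{An} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. \textbf{102} (1990), 429--445.

\bibitem{AKL} M. T. Anderson, P. B. Kronheimer and C. LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. \textbf{125} (1989), 637--642.

\bibitem{BO} J. Baldauf and T. Ozuch, \emph{Spinors and mass on weighted manifolds}, Comm. Math. Phys. \textbf{394} (2022), 1153--1172.

\bibitem{BZ} R. H. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. \textbf{319} (2017), 396--450.

\bibitem{BG} J.-P. Bourguignon and P. Gauduchon, \emph{Spineurs, op\'erateurs de Dirac et variations de m\'etriques}, Comm. Math. Phys. \textbf{144} (1992), 581--599.

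\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996), 189--237.

\bibitem{Ch} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009), 363--382.

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006), 119--154.

\bibitem{DWW} X. Dai, X. Wang and G. Wei, \emph{On the stability of Riemannian manifold with parallel spinors}, Invent. Math. \textbf{161} (2005), 151--176.

\bibitem{Ha1} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{Ha2} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem{HP1} S. Huang and Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

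\bibitem{HP2} S. Huang and Z. Peng, \emph{Local entropy and pseudolocality for complete Ricci flows}, arXiv:2612.05623.

\bibitem{Ko} B. Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. \textbf{22} (2014), 149--176.

\bibitem{LM} H. B. Lawson and M.-L. Michelsohn, \emph{Spin Geometry}, Princeton University Press, 1989.

\bibitem{Le} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.

\bibitem{LO} I. M. Lopez and T. Ozuch, \emph{Ancient and expanding spin ALE Ricci flows}, preprint, 2024.

\bibitem{Lu} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. \textbf{14} (2010), 1095--1110.

\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Sh} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989), 223--301.

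\bibitem{T1} P. M. Topping, \emph{Uniqueness and nonuniqueness for Ricci flow on surfaces: reverse cusp singularities}, Int. Math. Res. Not. (2012), 2356--2376.

\bibitem{T2} P. M. Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. \textbf{19} (2015), 1477--1492.

\bibitem{Wa} M. Y. Wang, \emph{Parallel spinors and parallel forms}, Ann. Global Anal. Geom. \textbf{7} (1989), 59--68.

\bibitem{W1} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\bibitem{W2} E. Witten, \emph{Instability of the Kaluza--Klein vacuum}, Nuclear Phys. B \textbf{195} (1982), 481--492.

\end{thebibliography}
\end{document}
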